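\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\tB}{\tilde{\mathcal B}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\CC}{\mathbf C}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\eps}{\epsilon}

\title{On the size of inhomogeneous quantum groups\\ beyond the Hecke condition}
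\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quantum groups $G$ generated by a quantum group $H$ and by translations whose $R$-matrix need not satisfy a quadratic equation. The translations may obey relations of any order and need not form a Koszul algebra. For $R$-matrices of Hodge type (all $R$-matrices, if $H$ is finite) we prove that every invariant choice of inhomogeneous terms gives a quantum group of correct size, with no consistency conditions. It is a cocycle twist of the quantum group with homogeneous relations and acts on an analogue of Minkowski space. For $H$ of Kac type, under conditions excluding linear terms, all $G$ of correct size arise in this way.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The structure of a quantum group $G$ made of a quantum group $H$ and translations $p_i$ was described by Podle\'s and Woronowicz \cite{PW}. Their Theorem 3.1 determines which inhomogeneous terms can be added to the commutation relations without changing the size of $G$. It requires $R^2=1$, or the Hecke condition $(R-Q)(R+1)=0$ with $Q$ not a root of unity. The relations are then quadratic and their consistency is decided in degree three. Criteria of this kind are now known for Koszul algebras in general (cf.\ e.g.\ \cite{BG}, \cite{WW}).

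For other $R$-matrices the translations form a Nichols algebra. It can have relations and consistency conditions in many degrees, and usually neither are known. The question of size is then the lifting problem of \cite{AS}. The method of \cite{Gu}, \cite{Ma}, \cite{AAGMV} produces liftings provided that certain algebras with deformed relations are nonzero. This has been verified family by family: for finite-dimensional Nichols algebras of diagonal type in \cite{AG}, and for several families over nonabelian groups, e.g.\ in \cite{ALS}, \cite{AGu}.

Here we prove it uniformly, without knowing the relations. Let $X$ be a minimal space of relations among the translations, and let $R$ be of Hodge type (Definition \ref{dH}). This holds if $R^2=1$, if the braid groups act through finite groups, and for every $R$ if $H$ is finite. Our main result, Theorem \ref{main}, says that \emph{every} invariant functional $T$ on $X$ defines a quantum group of correct size. The Nichols algebra may be infinite-dimensional, non-Koszul and infinitely presented. For $H$ of Kac type we also prove the converse, under conditions which exclude linear terms. Linear terms are allowed in \cite{PW} for the $R$-matrices considered there, and we do not extend that part of their theorem (see Remark \ref{limits}).

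In Section 1 we introduce a property of $R$ which we call cyclicity: all identities among the relations come from cyclically invariant tensors. In Section 2 we deduce it from the degeneration of a cyclic complex, using the calculus of \cite{CQ}. In Section 3 we prove this degeneration by a weight argument. In Section 4 we show that cyclicity gives Minkowski spaces of correct size. In Section 5 we construct and classify the quantum groups.

Section 3 rests on the description of Nichols algebras by perverse sheaves due to Kapranov and Schechtman \cite{KS1}, \cite{KS3}. That description was applied to their cohomology in \cite{Ch}. Xiong \cite{Xi} combines it with Hodge theory, and with the relation between rotation and the squared antipode, in a proposed proof of generation in degree one. The principle that degeneration of a circle action removes obstructions is known from \cite{KKP}.

We work over $\CC$. As in \cite{PW}, $\mathrm{Poly}(H)=(\cA,\Delta)$ is a Hopf algebra with invertible antipode $S$, and $a*\rho=(\rho\ot\id)\Delta a$, $\rho*a=(\id\ot\rho)\Delta a$. We say that $H$ is \emph{of Kac type} if $\cA$ is cosemisimple and $S^2=\id$, and \emph{finite} if $\cA$ is cosemisimple and finite-dimensional. Finite quantum groups are semisimple and of Kac type by the Larson--Radford theorems. We write $\Delta a=a_1\ot a_2$, denote left $\cA$-coactions by $v\mapsto v_{-1}\ot v_0$ and multiplications by $m$, and sum over repeated indices. YD stands for Yetter--Drinfeld.

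\section{Translations and their relations}

In this Section we describe the homogeneous relations and define cyclic $R$-matrices.

Let $\Lambda$ be a finite-dimensional representation of $H$, not necessarily irreducible. Let $f=(f_{ij})$ be a unital homomorphism from $\cA$ to matrices with $\Lambda_{ij}(f_{jk}*a)=(a*f_{ij})\Lambda_{jk}$. Denote by $\tB$ the Hopf algebra generated by $\cA$ and the $p_i$ with
\[
p_ia=(a*f_{ij})p_j,\qquad \Delta p_i=\Lambda_{ij}\ot p_j+p_i\ot1 .
\]
Then $V=\mathrm{span}\{p_i\}$ is a YD module with action $a\cdot v=a_1vS(a_2)$, and every finite-dimensional YD module arises in this way. The braiding of YD modules is $c(v\ot w)=v_{-1}\cdot w\ot v_0$. The matrix of $c^{-1}$ on $V\ot V$ is the transpose of $R_{ij,kl}=f_{il}(\Lambda_{jk})$.

One has $\tB=\cF\#\cA$, where $\cF=\bigoplus_nV^{\ot n}$ is the free braided Hopf algebra with $V$ primitive. Let $I\subset\cF$ be the sum of the kernels of the braided symmetrizers, and $\pi:\cF\to\cN=\cF/I$ the projection onto the Nichols algebra (see \cite{AS}). We put $\cB_0=\cN\#\cA$.

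\begin{defi}
A filtered bialgebra $\cB=\bigcup_{n\ge0}\cB^n$ with $\cB^0=\cA$ has \emph{correct size} if $\gr\cB\simeq\cB_0$ as graded bialgebras, identically on $\cA$.
\end{defi}

For $R^2=1$ this is the size found in \cite[Corollary 3.6]{PW}. From now on we assume:
\begin{itemize}
\item[a.] For each $n$ the representation of the braid group on $V^{\ot n}$ is completely reducible.
\end{itemize}
Let $\Sigma$ be the braided antipode of $\cF$ or $\cN$, and $\theta=\Sigma^2$. On $\cF_n$ the operator $\theta$ is the full twist of $n$ strands, and
\begin{equation}\label{theta}
\theta m=mc^2(\theta\ot\theta),\qquad \Delta\theta=c^2(\theta\ot\theta)\Delta .
\end{equation}
The map $\lambda=(\id\ot\pi)\Delta$ makes $\cF$ a right $\cN$-comodule algebra in the braided sense. For a right $\cN$-comodule $M$ we set $M^{\co}=\{y:\lambda y=y\ot1\}$. Put $\cK=\cF^{\co}$, so that $\cK_1=0$ and $\cK_2=\ker(1+c)$. By \cite[Proposition 3.6]{AAGMV}, $\cF$ is a cofree $\cN$-comodule and $I$ is generated by $\cK^+=\bigoplus_{n>0}\cK_n$. (The latter is stated there for left coinvariants; apply $\Sigma$.)

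\begin{lemm}\label{split}
1) There is a graded YD submodule $X\subset\cK^+$ with $I=X\oplus(VI+IV)$.

2) There is a graded $\cN$-colinear YD morphism $s:\cN\to\cF$ with $\pi s=\id$ and $s\theta=\theta s$.
\end{lemm}

\begin{proof}
Let $\cD_n$ be the commutant of the braid group in $\mathrm{End}\,V^{\ot n}$. By a.\ it is semisimple. It contains $\theta$, the action of $\cA$ and the coefficients of the coaction of $\cA$. In total degree $n$, products and coproducts are induced by linear combinations of braids. Hence they are $\cD_n$-linear, and $I_n$, $\cK_n$, $(VI+IV)_n$ are $\cD_n$-submodules.

ad 1) We have $I_n=\cK_n+(VI+IV)_n$. Take for $X_n$ a $\cD_n$-complement of $\cK_n\cap(VI+IV)$ in $\cK_n$.

ad 2) Put $s(1)=1$ and suppose that $s$ is defined in degrees below $n$. Colinearity in degree $n$ means
\[
\lambda s(y)-s(y)\ot1=(s\ot\id)(\Delta y-y\ot1),\qquad y\in\cN_n,
\]
where the right hand side is already known. Since $\cF$ is an injective comodule, there is a linear solution, and we may keep only its component of degree $n$. By semisimplicity there is a $\cD_n$-linear solution. Applying $\eps\ot\id$ gives $\pi s=\id$.
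\end{proof}

We fix such $X$ and $s$. The identities among the relations form the space $VI\cap IV$. Those in $VIV+I^2$ are trivial, and the quotient is $\mathrm{Tor}_3^{\cN}(\CC,\CC)$ by Govorov's formula.

\begin{defi}
A tensor $z=\sum_iv_i\ot k_i\in V\ot\cK_{n-1}$, $n\ge3$, is \emph{cyclic} if
\begin{equation}\label{cyc}
\sum_iv_ik_i=\sum_i\big((v_i)_{-1}\cdot k_i\big)(v_i)_0\quad\mbox{in }\cF .
\end{equation}
We call $R$ \emph{cyclic} if a.\ holds and the cyclic tensors span $VI\cap IV$ modulo $VIV+I^2$.
\end{defi}

\begin{rema}\label{hecke}
On $(VI\cap IV)_3$ both generators of the braid group act as $-1$, so all its elements are cyclic. If $\cN$ is Koszul, $\mathrm{Tor}_3$ lies in degree three. Therefore the $R$-matrices of \cite{PW}, for which a.\ holds and $\cN$ is Koszul (cf.\ \cite{AS}), are cyclic. The difficulty lies in the higher degrees.
\end{rema}

\section{The cyclic complex of translations}

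Here we reduce the cyclicity of $R$ to a property of the bar complex of $\cN$. Braided cyclic operators of the kind used below appear in \cite{AM}.

All comodules in this Section are right $\cN$-comodules in the category of YD modules. We extend $\theta$ to tensor products of copies of $\cF$ and $\cN$ by $\theta_{M\ot M'}=c^2(\theta\ot\theta)$. The \emph{rotation}
\[
t=t_{M,M'}=\big(c_{M',M}(\theta\ot\id)\big)^{-1}:M\ot M'\longrightarrow M'\ot M
\]
is natural in $M$, and natural in $M'$ for morphisms commuting with $\theta$. By the hexagon identities, rotating $M'\ot M''$ is the same as rotating first $M''$ and then $M'$.

\begin{lemm}\label{rot}
Let $M$ be a comodule and let $M'=\cF$ or $\cN$.

1) $t$ maps $(M\ot M')^{\co}$ onto $(M'\ot M)^{\co}$.

2) $\eps\ot\id:(\cN\ot M)^{\co}\to M$ is bijective, with inverse $t(\id\ot\Sigma)\lambda$.
\end{lemm}

\begin{proof}
ad 1) The coaction on $M'\ot M$ is $\alpha(\id\ot\lambda)$, where
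\[
\alpha=(\id\ot\id\ot m)(\id\ot c_{\cN,M}\ot\id)(\lambda\ot\id\ot\id).
\]
The inverse of $\alpha$ is obtained on replacing $m$ by $m(\Sigma\ot\id)$. Hence $(M'\ot M)^{\co}$ is the kernel of
\[
\delta_{M',M}=\id\ot\lambda-(\id\ot\id\ot\Sigma)(\id\ot c_{\cN,M})(\lambda\ot\id).
\]
The same holds with $M$ and $M'$ exchanged. Consider the invertible map
\[
\Theta=(\id\ot\id\ot\Sigma)(\id\ot c_{\cN,M'})\,c_{M',M\ot\cN}\,(\theta\ot\id\ot\id).
\]
Naturality of $c$ and \eqref{theta} give
\begin{align*}
\Theta(\id\ot\lambda)&=(\id\ot\id\ot\Sigma)(\id\ot c_{\cN,M'})(\lambda\ot\id)t^{-1},\\
\Theta(\id\ot\id\ot\Sigma)(\id\ot c_{\cN,M})(\lambda\ot\id)
&=(\id\ot c^2(\theta\ot\theta)\lambda)c_{M',M}=(\id\ot\lambda)t^{-1}.
\end{align*}
Thus $\Theta\delta_{M',M}=-\delta_{M,M'}t^{-1}$, which proves 1).

ad 2) The identity $\Delta\Sigma=c(\Sigma\ot\Sigma)\Delta$ shows that $\delta_{M,\cN}$ kills the image of $(\id\ot\Sigma)\lambda$. Conversely, applying $\eps$ to the middle factor of $\delta_{M,\cN}y=0$ gives $y=(\id\ot\Sigma)\lambda(\id\ot\eps)y$. Now use 1).
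\end{proof}

By \eqref{theta}, the spaces $\cN^{\ot(p+1)}$ with $m$, the unit and $t$ form a paracyclic module. This means that the axioms of a cyclic module hold except for $t^{p+1}=1$. Instead $t^{p+1}=Z^{-1}$, where $Z$ denotes $\theta$ of the whole tensor product. The normalized complex is the algebra of forms $\Omega^p=\cN\ot\bar\cN^{\ot p}$, where $\bar\cN=\cN/\CC1$, spanned by the $a_0da_1\cdots da_p$. Besides $d$ it carries the operators
\begin{gather*}
b(\alpha\,da)=(-1)^{|\alpha|}(m-mt)(\alpha\ot a),\\
\kappa(\alpha\,da)=(-1)^{|\alpha|}m(d\ot\id)t(\alpha\ot a),\qquad
B=\sum_{j=0}^p\kappa^jd\quad\mbox{on }\Omega^p,
\end{gather*}
with $b=0$ and $\kappa=Z^{-1}$ on $\Omega^0$. They satisfy the standard identities (\cite{GJ}, \cite{CQ})
\begin{equation}\label{ids}
\begin{gathered}
b^2=B^2=0,\qquad bd+db=1-\kappa,\qquad bB+Bb=1-Z^{-1},\\
\kappa^{p+1}d=Z^{-1}d\quad\mbox{on }\Omega^p .
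\end{gathered}
\end{equation}

By Lemma \ref{rot} the coinvariants form a paracyclic submodule, with normalized complex $C_p=(\Omega^p)^{\co}$. We identify $\bar\cN$ with $\cN^+$. Then $\eps\ot\id$ identifies $(C,b)$ with the bar complex
\[
C_p=(\cN^+)^{\ot p},\qquad
b[a_1|\dots|a_p]=\sum_{i=1}^{p-1}(-1)^i[a_1|\dots|a_ia_{i+1}|\dots|a_p].
\]
Let $C(n)$ be its part of total degree $n$. By a., $Z$ is diagonalizable on $C(n)$. By \eqref{ids}, its eigenspaces other than the fixed part $C(n)^Z$ are $b$-acyclic. The fixed part is a \emph{mixed complex}: $b^2=B^2=bB+Bb=0$.

We call a bounded mixed complex \emph{degenerate} if every $b$-cycle $z_p$ extends to a sequence $z_p,z_{p+2},\dots$ with $Bz_q+bz_{q+2}=0$. Equivalently, negative cyclic homology maps onto $b$-homology. This property passes to direct sums and summands. It is also invariant under morphisms of mixed complexes which are quasi-isomorphisms for $b$.

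\begin{prop}\label{degcyc}
If all $C(n)^Z$ are degenerate, then $R$ is cyclic.
\end{prop}

\begin{proof}
Put $\omega(a,a')=s(aa')-s(a)s(a')\in I$ and define $\psi:C_3\to\cF$ by
\[
\psi[a_1|a_2|a_3]=\omega(a_1,a_2)s(a_3).
\]
Expanding $\omega$ one finds
\begin{equation}\label{bound}
-\psi b[a_1|a_2|a_3|a_4]=s(a_1)\omega(a_2,a_3)s(a_4)+\omega(a_1,a_2)\omega(a_3,a_4)\in VIV+I^2 .
\end{equation}
Let $u=\sum v\ot y\ot v'\in(VI\cap IV)_n$, with $v,v'\in V$. Then $-\sum[v|\pi y|v']$ is a cycle, and $\psi$ maps it to $\sum v\,s(\pi y)\,v'\equiv u$ modulo $VIV$. Its component $z_3$ in $C(n)^Z$ differs from it by a boundary. By \eqref{bound} it suffices to find a cyclic tensor congruent to $\psi(z_3)$ modulo $VIV+I^2$.

Extend $z_3$ to a sequence $z_3,z_5,\dots$ as above and put
\[
y_p=\frac{c_p}{p+1}\sum_{j=0}^p\kappa^jz_p,\qquad c_3=1,\quad c_{p+2}=-\frac{2c_p}{p+1}.
\]
The operator $\kappa$ commutes with $b$ and $d$, and $\kappa B=B$ on $C(n)^Z$. Hence $by_3=0$ and
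\[
by_{p+2}=-c_{p+2}Bz_p=(1+\kappa)dy_p .
\]
So the finite sum $y=y_3+y_5+\cdots$ is a coinvariant element of $\Omega^{\rm odd}=\Omega^{\rm ev}\ot\bar\cN$ with
\begin{equation}\label{ycycle}
(b-d-\kappa d)y=0 .
\end{equation}
Moreover $y_3-z_3$ is a boundary, because $(1-\kappa)z_3=bdz_3$.

Give $\Omega^{\rm ev}$ the Fedosov product $m_\circ(\alpha\ot\alpha')=\alpha\alpha'-d\alpha\,d\alpha'$. By \cite{CQ}, for any unital linear map $s$ between algebras,
\[
\hat s(a_0da_1\cdots da_{2k})=s(a_0)\omega(a_1,a_2)\cdots\omega(a_{2k-1},a_{2k})
\]
is a homomorphism for this product. In our case $\hat s:\Omega^{\rm ev}\to\cF$ is also a colinear YD morphism. For even $\alpha$, the definitions of $b$ and $\kappa$ give
\[
(m_\circ-m_\circ t)(\alpha\ot a)=(b-d-\kappa d)(\alpha\,da).
\]
Put $\bar\cF=\cF/\CC1$ and $w=(\hat s\ot s)y\in(\cF\ot\bar\cF)^{\co}$. Then \eqref{ycycle} yields $(m-mt)w=0$. We write $w=\sum_{k\ge1}w_k$ with $w_k\in I_{n-k}\ot\cF_k$.

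Next we differentiate the second factor of $w$. Give $V$ the trivial $\cN$-coaction and define $D:\bar\cF\to\cF\ot V\ot\cF$ by
\[
D(v_1\cdots v_k)=\sum_iv_1\cdots v_{i-1}\ot v_i\ot v_{i+1}\cdots v_k .
\]
The injection $g\ot v\ot g'\mapsto gv\ot g'-g\ot vg'$ into $\cF\ot\cF$ is colinear, since $v\ot1-1\ot v$ is coinvariant. It sends $Dg$ to $g\ot1-1\ot g$. Hence $D$ is colinear, and Lemma \ref{rot} gives
\[
z:=(m\ot\id)\,t_{\cF\ot V,\cF}\,(m\ot\id\ot\id)(\id\ot D)w\ \in\ (\cF\ot V)^{\co}=\cK\ot V .
\]
Identify all these tensors with elements of $V^{\ot n}$, and let $\tau=c_{V,V^{\ot(n-1)}}^{-1}$ be the rotation of one letter. The rotation of $\cF_k$ is $\tau^k$. Therefore
\[
z=\sum_k(1+\tau+\dots+\tau^{k-1})w_k,\qquad
(1-\tau)z=\sum_k(1-\tau^k)w_k=(m-mt)w=0 .
\]
Thus $z=\tau z\in V\ot\cK_{n-1}$, and $z=\tau^{-1}z$ is the condition \eqref{cyc}.

Finally, $\tau^jw_k\in VIV$ for $0<j<k$, so $z\equiv m(w)$. The terms of $m(w)$ coming from $y_5,y_7,\dots$ lie in $I^2$. The terms $s(a_0)\omega(a_1,a_2)s(a_3)$ with $a_0\in\cN^+$ lie in $VIV$. Hence $z\equiv\psi(y_3)\equiv\psi(z_3)$ modulo $VIV+I^2$.
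\end{proof}

\section{$R$-matrices of Hodge type}

In this Section we prove the degeneration required in Proposition \ref{degcyc}. We regard representations of the braid group as local systems on the space of $n$-element subsets of $\CC$.

\begin{defi}\label{dH}
$R$ is \emph{of Hodge type} if a.\ holds and each irreducible summand of each $V^{\ot n}$ occurs in the complexification of a polarizable variation of rational Hodge structure with quasi-unipotent local monodromy.
\end{defi}

\begin{prop}\label{exH}
$R$ is of Hodge type if every braid group acts on $V^{\ot n}$ through a finite group. If $H$ is finite, every $R$ is of Hodge type.
\end{prop}

\begin{proof}
An irreducible representation of a finite group occurs in the regular representation, which defines a polarizable variation of type $(0,0)$.

If $H$ is finite, its finite-dimensional YD modules form a modular fusion category. As a representation of the pure braid group, $V^{\ot n}$ is a sum of genus zero conformal blocks of this category. These have finite local monodromy. By Godfard's theorem \cite{Go} they are semisimple, are defined over CM fields and carry polarized variations of Hodge structure over those fields. Restrict scalars to the rationals and push forward from ordered to unordered configurations.
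\end{proof}

If $\cA$ is the group algebra or the function algebra of a finite group, the first case already applies \cite{ERW}. The main result of this Section is

\begin{theo}\label{hodge}
Every $R$-matrix of Hodge type is cyclic.
\end{theo}

We first state the results used in the proof. Fix $n$. Let $Y$ be the space of monic polynomials of degree $n$, with origin $o=x^n$. Let $Y_k\subset Y$ consist of the polynomials with at most $k$ distinct roots. Let $\cP$ be the category of complex perverse sheaves on $Y$ constructible for the stratification by multiplicities of roots.

\medskip\noindent
\emph{Perverse sheaves.} Let $(\mathbf a_i)$ be the universal connected graded bialgebra in a braided category. Let $\mathbf P_n$ be the category of the products $\mathbf a_\alpha=\mathbf a_{\alpha_1}\ot\dots\ot\mathbf a_{\alpha_p}$ with $\alpha_i>0$ and $\sum\alpha_i=n$. Its morphisms are generated by products, coproducts and braidings. The main theorem of \cite{KS3} identifies $\cP$ with the category of linear functors from $\mathbf P_n$ to finite-dimensional vector spaces. We write $F(\alpha)$ for the value on $\mathbf a_\alpha$ of the functor corresponding to $F\in\cP$. The sheaf is the Cousin complex of the functor (\cite{KS1}, \cite{KS2}), which gives:
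\begin{itemize}
\item[(K1)] Let $C_p(F)$ be the sum of the $F(\alpha)$ over $\alpha$ with $p$ parts, with the bar differential $b$. Then $H_p(C(F))=H^{-p}(F_o)$, naturally in $F$.
\item[(K2)] $F$ is supported on $Y_k$ iff $F(\alpha)=0$ for all $\alpha$ with more than $k$ parts. In that case, on the stratum of a type $\alpha$ with $k$ parts, $F$ is a shifted local system with fibre $F(\alpha)$. Its monodromy is given by the braiding, up to a sign character.
\end{itemize}
The formulas for $B$ and $Z$ on the bar complex in Section 2, and the proofs of their properties, use only the structure morphisms of a connected graded braided bialgebra. (The maps $\Sigma^{\pm1}$ are finite expressions in these in each degree, and the coinvariants are the image of the split injection of Lemma \ref{rot}.2.) So they apply to $(\mathbf a_i)$. We obtain operators $B,Z$ on $C(F)$, natural in $F$, with $B^2=0$ and $bB+Bb=1-Z^{-1}$.

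By \eqref{theta}, $Z$ commutes with all morphisms of $\mathbf P_n$. Thus it is an automorphism of $F$ itself, natural in $F$. In the situation of (K2), the antipode of each factor acts on $F(\alpha)$ as $-1$, since its other terms factor through objects with more parts. Consequently:
\begin{itemize}
\item[(K3)] If $F$ is supported on $Y_k$, then on $Y_k\setminus Y_{k-1}$ the automorphism $Z$ is the monodromy along a full rotation of the plane.
\end{itemize}

\noindent
\emph{Weights.} We use mixed Hodge modules \cite{Sa}. The intermediate extension of a variation as in Definition \ref{dH} is pure. If $F$ is pure of weight $w$, then $H^r(F_o)$ has weights $\le w+r$ and $H^r(Y,F)$ has weights $\ge w+r$. If moreover $F$ lies in $\cP$, restriction identifies these two spaces, because dilations preserve the strata and contract $Y$ to $o$. Hence, as in \cite{Sp},
\begin{equation}\label{pure}
H^r(F_o)\mbox{ is pure of weight }w+r .
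\end{equation}

\noindent
\emph{Beilinson's functors.} For $k\ge2$ consider the symmetric function of the roots
\[
g_k=\sum_{|A|=k}\ \prod_{i<i',\ i,i'\in A}(x_i-x_{i'})^2,\qquad A\subset\{1,\dots,n\}.
\]
At a polynomial with exactly $k$ distinct roots, it equals their discriminant times the product of their multiplicities. So its zero set in $Y_k$ is $Y_{k-1}$. Let $j:Y_k\setminus Y_{k-1}\to Y_k$ be the inclusion. For $M$ on $Y_k\setminus Y_{k-1}$ there are natural exact sequences (\cite{Be}; for Hodge modules see \cite{Sa})
\begin{equation}\label{beil}
0\to j_!M\to\Xi M\stackrel{\nu}{\to}\Psi M(-1)\to0,\qquad
0\to\Psi M\stackrel{\iota}{\to}\Xi M\to j_*M\to0 .
\end{equation}
Here $\Psi M$ is supported on $Y_{k-1}$, and $j_!M\to j_*M$ is the canonical map. Both $\Xi M$ and $\Psi M$ are natural subquotients of $j_*(M\ot g_k^*\mathbb J)$. The local system $\mathbb J$ on $\CC^*$ is a sufficiently large unipotent Jordan block, and its logarithm of monodromy, suitably normalized, induces both $\iota\nu$ and $\nu\iota$.

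\medskip
Let $\cM_k$ be the category of mixed Hodge modules supported on $Y_k$ whose complexified perverse sheaf lies in $\cP$ and has unipotent $Z$. On such sheaves put
\[
N=\log Z,\qquad B'=B\,\frac{N}{1-e^{-N}},\qquad\mbox{so that}\quad bB'+B'b=N .
\]
A \emph{curved complex} in $\cM_k$ is a bounded chain complex $(F_\bullet,\partial)$ in $\cM_k$ with maps $\sigma:F_i\to F_{i+1}$ such that
\[
\sigma^2=0,\qquad\partial\sigma+\sigma\partial=-N .
\]
We require each $\sigma$ to be a complex linear combination of morphisms of Hodge modules $F_i\to F_{i+1}(-1)$. The total space $C(F_\bullet)=\bigoplus C_p(F_i)$ is then a mixed complex, with operators $b+(-1)^p\partial$ and $B'+(-1)^p\sigma$.

\begin{lemm}\label{shrink}
Let $F_\bullet$ be a curved complex in $\cM_k$, $k\ge2$. There are curved complexes $F'_\bullet$ in $\cM_k$ and $F''_\bullet$ in $\cM_{k-1}$, and morphisms of complexes of Hodge modules $F_\bullet\leftarrow F'_\bullet\to F''_\bullet$ commuting with $\sigma$, which induce quasi-isomorphisms on $C$ and on the stalks at $o$.
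\end{lemm}

\begin{proof}
For $F\in\cM_k$ put $M=j^*F$ and $\Psi F=\Psi M$. Let $EF\subset\Xi M\oplus F$ be the fibre product of $\Xi M$ and $F$ over $j_*M$. From \eqref{beil} we get natural exact sequences
\begin{equation}\label{two}
0\to\Psi F\stackrel{\iota}{\to}EF\to F\to0,\qquad
0\to j_!M\to EF\to\Phi F\to0 .
\end{equation}
The second defines $\Phi F$, which is supported on $Y_{k-1}$. We also write $\nu$ for the composite $EF\to\Xi M\to\Psi F(-1)$. It vanishes on $j_!M$.

Along a full rotation $g_k$ winds $k(k-1)$ times around $0$, on every stratum of $Y_k\setminus Y_{k-1}$. An endomorphism of $j_*(M\ot g_k^*\mathbb J)$ is determined by its restriction to this open set. Hence (K3) and the naturality of $Z$ show that $Z$ is unipotent on all objects in \eqref{two}, and that
\begin{equation}\label{logs}
N_{EF}=E(N_F)+e\,\iota\nu,\qquad N_{\Psi F}=\Psi(N_F)+e\,\nu\iota ,
\end{equation}
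where the constant $e$ depends only on $k$.

Define $F'_i=EF_i\oplus\Psi F_{i-1}$ with
\[
\partial'(y,y')=(\partial y+\iota y',\,-\partial y'),\qquad
\sigma'(y,y')=(\sigma y,\,-e\nu y-\sigma y').
\]
Here $\partial$ and $\sigma$ act by functoriality, so they commute with $\iota$ and $\nu$. Thus $\partial'^2=\sigma'^2=0$, and
\[
(\partial'\sigma'+\sigma'\partial')(y,y')=\big(-E(N)y-e\iota\nu y,\ -\Psi(N)y'-e\nu\iota y'\big).
\]
By \eqref{logs}, $F'_\bullet$ is a curved complex.

The projection $F'_\bullet\to F_\bullet$ commutes with $\sigma$ and is a quasi-isomorphism by \eqref{two}. It remains one after applying the exact functors $C_p$, or taking the stalk. The objects $j_!j^*F_i\subset EF_i$ form a subcomplex stable under $\sigma'$. Let $F''_\bullet$ be the quotient; it lies in $\cM_{k-1}$. Since $o\in Y_{k-1}$, each $j_!j^*F_i$ has zero stalk at $o$, and its bar complex is acyclic by (K1). This proves the claim for $F'_\bullet\to F''_\bullet$.
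\end{proof}

\begin{prop}\label{degen}
If $F\in\cM_n$ is pure and $Z=1$ on $F$, then $(C(F),b,B)$ is degenerate.
\end{prop}

\begin{proof}
Regard $F$ as a curved complex in degree $0$ with $\sigma=0$. Apply Lemma \ref{shrink} for $k=n,\dots,2$. We reach a curved complex $F_\bullet$ in $\cM_1$, and it suffices to treat $C(F_\bullet)$.

By (K1) and (K2), $C(F_i)$ consists of the single space $Q_i=H^{-1}((F_i)_o)$, on which $b=B'=N=0$. So our mixed complex is $(Q_\bullet,\partial,\sigma)$, up to sign and shift. The $Q_i$ are mixed Hodge structures. The map $\partial$ is strict for the weight filtration $W$, and $\sigma W_a\subset W_{a-2}$. Let $w$ be the weight of $F$ and put $w_i=w-1-i$. By \eqref{pure}, $H_i(Q_\bullet)=H^{-1-i}(F_o)$ is pure of weight $w_i$.

A class in $H_i(Q_\bullet)$ has a representative $z_i\in W_{w_i}Q_i$. Then $\sigma z_i$ is a cycle in $W_{w_i-2}Q_{i+1}$. Since $w_i-2<w_{i+1}$, it is a boundary. By strictness, $\sigma z_i=-\partial z_{i+2}$ with $z_{i+2}\in W_{w_{i+2}}Q_{i+2}$. Now $\partial\sigma z_{i+2}=\sigma^2z_i=0$, so the argument can be repeated. This gives the required sequence.
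\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}]
The bialgebra $\cN$ defines $F\in\cP$ with $F(\alpha)=\cN_{\alpha_1}\ot\dots\ot\cN_{\alpha_p}$ and $C(F)=C(n)$. The products $V^{\ot n}\to F(\alpha)$ are surjective and the coproducts $F(\alpha)\to V^{\ot n}$ are injective. So $F$ has no nonzero subobject or quotient supported on $Y_{n-1}$. It is therefore the intermediate extension of $V^{\ot n}$, twisted by the sign character (cf.\ \cite{KS1}).

It follows that $C(n)^Z$ is a direct sum of complexes $C(j_{!*}L[n])$, where $L$ is irreducible and the full twist acts trivially on it. Each $L$ is a summand of the complexification of a variation $\mathbb L$ as in Definition \ref{dH}. The full twist is central, so its fixed part in $\mathbb L$ is a rational subsystem whose complexification is a sum of isotypic components. It is a subvariation by \cite[1.13]{De}, and we replace $\mathbb L$ by it. Proposition \ref{degen} applies to $j_{!*}\mathbb L[n]$. Hence $C(n)^Z$ is degenerate, and Proposition \ref{degcyc} finishes the proof.
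\end{proof}

\section{Quantum Minkowski spaces}

Here we show that, for cyclic $R$, invariant constants can be added freely to the relations of $\cN$. No assumption on $H$ is needed. A functional $T$ on an $\cA$-module is called \emph{invariant} if $T(a\cdot x)=\eps(a)T(x)$.

\begin{theo}\label{mink}
Let $R$ be cyclic and $T:X\to\CC$ invariant. Then the filtered algebra
\[
\cC_T=\cF/(x-T(x)1:\ x\in X)
\]
satisfies $\gr\cC_T=\cN$. Each $k\in\cK$ equals a scalar $\chi(k)$ in $\cC_T$. The functional $\chi$ is invariant and extends $T$, and $\chi|_{\cK_n}$ depends only on the values of $T$ in degrees $\le n$.
\end{theo}

\begin{proof}
Let $P_n$ be spanned by the elements $u(x-T(x))u'$ with $u,x,u'$ homogeneous of total degree $\le n$. Since $T$ is invariant, $P_n$ is an $\cA$-submodule. It is also an $\cN$-subcomodule. Indeed, $\lambda$ is multiplicative, $r=x-T(x)$ is coinvariant, and $(u\ot y)(r\ot1)=u(y_{-1}\cdot r)\ot y_0$. The components of degree $n$ of the elements of $P_n$ fill $I_n$. So $\gr\cC_T=\cN$ will follow from
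\begin{equation}\label{pbw}
P_n\cap\cF_{\le n-1}=P_{n-1},
\end{equation}
which we prove by induction, starting from $P_0=P_1=0$.

Assume \eqref{pbw} below $n$. The filtered comodule $\cF_{\le n-1}/P_{n-1}$ then has associated graded $\cN_{\le n-1}$. The leading term of a coinvariant element is coinvariant, and $\cN^{\co}=\CC1$. Hence for $k\in\cK_l$, $l<n$, there is a unique scalar $\chi(k)$ with $k-\chi(k)\in P_l$. By uniqueness $\chi$ is invariant.

Each $y\in I_l$, $l<n$, is the leading term of some $\tilde y\in P_l$, unique modulo $P_{l-1}$. We obtain linear maps
\[
\phi:VI_{n-1}\to\cF/P_{n-1},\quad vy\mapsto v\tilde y,\qquad
\phi':I_{n-1}V\to\cF/P_{n-1},\quad yv\mapsto\tilde yv .
\]
One has $P_n=P_{n-1}+VP_{n-1}+P_{n-1}V+\{x-T(x):x\in X_n\}$ and $X_n\cap(VI+IV)=0$. Therefore \eqref{pbw} holds if $\phi=\phi'$ on $(VI\cap IV)_n$. Since $R$ is cyclic, three kinds of elements have to be checked.

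On $vyv'\in VIV$ both maps give $v\tilde yv'$. On $yy'\in I^2$ they give $y\tilde y'$ and $\tilde yy'$, and both are congruent to $\tilde y\tilde y'$ modulo $P_{n-1}$. On a cyclic tensor $z=\sum_iv_ik_i$, \eqref{cyc} and the invariance of $\chi$ give
\[
\phi'(z)=z-\sum_i\chi\big((v_i)_{-1}\cdot k_i\big)(v_i)_0=z-\sum_i\chi(k_i)v_i=\phi(z).
\]
This proves \eqref{pbw}. The statements on $\chi$ follow from its construction.
\end{proof}

\section{Size and classification of inhomogeneous quantum groups}

In this Section we pass from $\cC_T$ to the quantum group acting on it, along the lines of \cite{Gu}, \cite{Ma}, \cite{AAGMV}. From now on $\Delta$ is the coproduct of $\tB$ and of its quotients.

The algebra $\cK$ consists of the right $\cB_0$-coinvariants of $\tB$, so $\Delta\cK\subset\tB\ot\cK$. For $T$ and $\chi$ as in Theorem \ref{mink} we can therefore put
\[
r_k=\chi*k-\chi(k)1\quad(k\in\cK),\qquad J_T=(r_x:\ x\in X),\qquad\cB_T=\tB/J_T .
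\]
For a quadratic relation $x=x_{ij}p_ip_j$ and $T(x)=-x_{ij}T_{ij}$ one gets
\[
r_x=x_{ij}(p_ip_j+T_{ij}-\Lambda_{ik}\Lambda_{jl}T_{kl}).
\]
This is the relation of \cite[Theorem 3.1]{PW} with $\eta=0$.

On any YD module define $U(v)=S(v_{-1})\cdot v_0$. If $\Delta v=v\ot1+v_{-1}\ot v_0$, then $S(v)=-S(v_{-1})v_0$, whence
\begin{equation}\label{U}
S^2(v)=S(v_{-1})v_0S^2(v_{-2})=U(v).
\end{equation}
For the classification we use the following conditions:
\begin{itemize}
\item[b.] $H$ is finite, or $H$ is of Kac type and $1$ is not an eigenvalue of $U$ on $V$.
\item[c.] There is no nonzero YD morphism $X\to V$.
\end{itemize}
For quadratic relations, c.\ follows from the standing assumptions of \cite[Section 2]{PW}. The main result of the paper is

\begin{theo}\label{main}
Let $R$ be of Hodge type (for finite $H$ this is no restriction), or more generally cyclic.

1) For every invariant $T:X\to\CC$, $\cB_T$ is a Hopf algebra of correct size. It is a $2$-cocycle twist of $\cB_0$. It coacts on $\cC_T$ by $x_i\mapsto\Lambda_{ij}\ot x_j+p_i\ot1$, where $x_i$ is the image of $p_i$ in $\cC_T$.

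2) Assume b.\ and c. Then a filtered bialgebra $\cB$ with $\cB^0=\cA$ has correct size if and only if $\cB\simeq\cB_T$, identically on $\cA$, for an invariant $T:X\to\CC$.
\end{theo}

\begin{proof}
By Theorem \ref{hodge}, $R$ is cyclic.

ad 1) Let $J$ be the ideal generated by all $r_k$, $k\in\cK$. One has $\eps(r_k)=0$ and
\begin{equation}\label{coid}
\Delta r_k=k_1\ot r_{k_2}+r_k\ot1,\qquad a_1r_kS(a_2)=r_{a\cdot k}\quad(a\in\cA),
\end{equation}
where the second formula uses the invariance of $\chi$. So $J$ is a biideal. For homogeneous $k\in\cK^+$ the leading term of $r_k$ is $k$. Hence $I\#\cA\subset\gr J_T\subset\gr J$.

Let $\cE=\cC_T\#\cA$. It is a quotient algebra of $\tB$, and $\gr\cE=\cB_0$ by Theorem \ref{mink}. Consider the filtered homomorphism
\[
\gamma:\tB\to\cE\ot\cE^{\rm op},\qquad\gamma(y)=y_1\ot S(y_2).
\]
Since $k=\chi(k)$ in $\cE$ for $k\in\cK$, we have
\[
\gamma(\chi*k)=k_1\ot S(k_2)\chi(k_3)=k_1\ot S(k_2)k_3=\chi(k)\,1\ot1 .
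\]
Thus $\gamma(J)=0$. The composite $(\id\ot\eps)\gr\gamma$ is the projection $\tB\to\cB_0$. Therefore $\gr J\subset I\#\cA$. It follows that $J=J_T$ and $\gr\cB_T=\cB_0$.

The element $\Delta(x-T(x))$ vanishes both in $\cB_T\ot\cE$ and in $\cE\ot\cB_0$. So $\cE$ is a $(\cB_T,\cB_0)$-bicomodule algebra, and the left coaction restricts to $\cC_T$ as stated. Both Galois maps are bijective, because their associated graded maps are those of $\cB_0$. The map $s\ot\id:\cB_0\to\cE$ is an isomorphism of right comodules. Thus $\cE$ is a cleft bi-Galois object, and by \cite{Sch} the bialgebra $\cB_T$ is a $2$-cocycle twist of $\cB_0$. In particular it is a Hopf algebra.

ad 2) Let $\cB$ have correct size. It is a filtered Hopf algebra, since $\cB^0$ is a Hopf algebra. We first find an $\cA$-bimodule $\Gamma$ with
\[
\cB^1=\cA\oplus\Gamma,\qquad\Delta\Gamma\subset\Gamma\ot\cA+\cA\ot\Gamma .
\]
If $H$ is finite, $\cA$ is the coradical of $\cB$, and there is an $\cA$-bilinear coalgebra projection $\cB\to\cA$ (\cite{AMS}, cf.\ \cite[Section 4]{AAGMV}). Take its kernel in $\cB^1$. In the other case of b., take $\Gamma=(S^2-\id)\cB^1$. This works because $S^2$ is a bialgebra automorphism fixing $\cA$, and $S^2-\id$ is invertible on $\cB^1/\cA=V\ot\cA$ by \eqref{U}.

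The identification $\Gamma=\cB^1/\cA$ lifts $V$ to $\cB$. It defines a filtered bialgebra map $\tB\to\cB$ whose associated graded map is the projection onto $\cB_0$. So $\cB=\tB/J$ with $\gr J=I\#\cA$.

We construct $T$ by induction on the degree, so that $r_x\in J$ for all $x\in X$. Suppose this is done on $X_{<n}$, and provisionally extend $T$ by zero. The ideal generated by the $r_x$, $x\in X_{<n}$, lies in both $J$ and $J_T$, and has the same leading terms as these in degrees below $n$. Hence $r_k\in J$ for all $k\in\cK_{<n}$. Let $y(x)\in\cB$ be the image of $r_x$ for $x\in X_n$. By \eqref{coid},
\begin{equation}\label{prim}
\Delta y(x)=y(x)\ot1+x_{-1}\ot y(x_0),\qquad y(a\cdot x)=a_1y(x)S(a_2).
\end{equation}
For $l\ge2$ the component of bidegree $(l-1,1)$ of the coproduct is injective on $\cN_l\#\cA$. So \eqref{prim} forces $y(x)\in\cB^1=\cA\oplus V\cA$. Each of the two components of $y$ satisfies \eqref{prim}. For the second component this says that it is a YD morphism $X_n\to V$, so it vanishes by c. Thus $y(x)\in\cA$.

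Let $h$ be the Haar functional of $\cA$. It is a trace since $S^2=\id$, and therefore $h(a_1a'S(a_2))=\eps(a)h(a')$. Redefine $T$ on $X_n$ by $T(x)=h(y(x))$. This functional is invariant by \eqref{prim}. Applying $\id\ot h$ to \eqref{prim} gives
\[
y(x)+x_{-1}T(x_0)-T(x)1=0 .
\]
The left hand side is the image of the new $r_x$, which completes the induction. We get $J_T\subset J$, and equality follows by comparing leading terms.
\end{proof}

\begin{coro}\label{irr}
Let $H$ be of Kac type, $\Lambda$ irreducible and $R$ of Hodge type. Then $U$ acts on $V$ as a scalar $q$. Suppose that $q\ne1$ and that $q^{n-1}\neq1$ whenever $X_n\ne0$. Then the bialgebras of correct size are exactly the $\cB_T$, and all are cocycle twists of $\cB_0$. This applies if $\cN$ is quadratic and $q\neq1$, or if $q=-1$ and $X$ lies in even degrees.
\end{coro}

\begin{proof}
Since $S^2$ fixes $\cA$, \eqref{U} shows that $U$ intertwines $\Lambda$ with itself. So $U=q$, and $S^2=q^n$ on $\cF_n$. The space $X_n$ embeds into $\cF/(I_{<n})$ and is primitive there. Hence \eqref{U} gives $U=q^n$ on $X_n$. YD morphisms commute with $U$, so c.\ holds. Condition b.\ holds as $q\neq1$.
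\end{proof}

\begin{rema}
Let $\cA$ be the group algebra of the symmetric group on any number of letters. Let $V$ have a basis $p_t$ indexed by transpositions, with $\Delta p_t=t\ot p_t+p_t\ot1$ and $g\cdot p_t=\mathrm{sgn}(g)p_{gtg^{-1}}$. For any $\beta,\gamma\in\CC$, Theorem \ref{main} gives a Hopf algebra of correct size in which $p_t^2=0$ and
\[
p_tp_u+p_up_t=\beta(1-tu),\qquad p_tp_u+p_up_{tut}+p_{tut}p_t=\gamma(1-tu).
\]
The first relation is for disjoint $t,u$ and the second for noncommuting $t,u$. One may put $T=0$ in higher degrees, and no knowledge of the higher relations of $\cN$ is needed.
\end{rema}

\begin{rema}
Condition c.\ appears in \cite{AKM} as a criterion for the rigidity of $\cN$ as a braided bialgebra, and is verified there for finite-dimensional Nichols algebras of diagonal type. Theorem \ref{main} shows that over any finite-dimensional semisimple $\cA$ this condition alone makes all liftings of $\cN$ cocycle deformations. For finite-dimensional $\cN$ of diagonal type that conclusion is due to \cite{AG}.
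\end{rema}

\begin{rema}\label{limits}
Part 1) of Theorem \ref{main} needs neither b.\ nor c. In part 2) they cannot simply be dropped. Without c., enveloping algebras of nonabelian Lie algebras occur already for trivial $H$. Without b., the terms $\eta$ of \cite{PW} can occur, as they do for quantum Poincar\'e groups. We do not classify these linear terms for general $R$. We also do not know whether c.\ holds for every finite-dimensional Nichols algebra.
\end{rema}

\end{document}
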